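# Large deviations for the dynamics of the Coulomb gas in dimension three and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a full large deviation principle on path space for the empirical measure of $N$ Brownian particles with repulsive mean-field Coulomb interaction in $\mathbb R^d$, for every $d\ge3$. There is no cutoff or smallness assumption, and the lower bound is not restricted to regular paths. The rate function is the relative entropy with respect to the law of the frozen McKean–Vlasov equation. The main tool is a new inequality: for a nonnegative density $\rho$ with Coulomb field $E$, the dissipation $\int|E|^2\rho$ controls the Onsager-critical Besov norm of $E$. It rests on an exact sum-of-squares formula for the dissipation.

## 1. Introduction

### 1.1 Setting

Fix $d\ge3$ and $T>0$. Let $\omega=|S^{d-1}|$ and
$$g(x)=\frac{|x|^{2-d}}{(d-2)\omega},\qquad K=-\nabla g=\frac{x}{\omega|x|^d},\qquad \operatorname{div}K=\delta_0 .$$
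We study the system
$$dX^i_t=F_i\,dt+dW^i_t,\qquad F_i=\frac1N\sum_{j\ne i}K(X^i_t-X^j_t),\qquad X_0^i=x_i^N,\tag{1.1}$$
where the $W^i$ are independent Brownian motions. Any positive coupling constant and temperature reduce to (1.1) by rescaling space and time. Put $H_N(\mathbf x)=\frac1N\sum_{i<j}g(x_i-x_j)$. Our only assumption is:

**(A)** $\frac1N\sum_i\delta_{x_i^N}$ converges weakly to a probability measure $\mu_0$ with bounded density, and $H_N(\mathbf x^N)\le C_0N$.

For example, (A) holds for almost every i.i.d. sample from $\mu_0$.

Let $\mathcal X=C([0,T];\mathbb R^d)$, with coordinate process $X$ and canonical filtration $(\mathcal F_t)$. Give $\mathcal P(\mathcal X)$ the weak topology. We seek a large deviation principle (LDP) for
$$\mu^N=\frac1N\sum_i\delta_{X^i}\in\mathcal P(\mathcal X).$$

### 1.2 Previous results

For regular interactions, the LDP goes back to Dawson and Gärtner [DG]; see also [BDF]. Fischer [Fi] showed for broad classes of systems that the rate function has the form $R(\theta\|\Psi(\theta))$. Here $R$ is relative entropy, and $\Psi(\theta)$ is the law of one particle moving in the field frozen at $\theta$.

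For singular interactions, the best results I know are these.

* Hoeksema, Holding, Maurelli and Tse [HHMT] prove the path-space LDP for forces of size $|x|^{-\alpha}$, $\alpha<1$. Their rate is $R(\theta\|\Psi(\theta))$ on measures of finite entropy with respect to Wiener measure, and $+\infty$ elsewhere.
* For forces of size $|x|^{-1}$, Chen and Ge [CG] (planar vortices) and Hess-Childs [HC] (logarithmic repulsion, $d\ge3$) prove a full LDP for the flow of time marginals on the torus.
* For potentials $|x|^{-s}$ with $0<s<d-2$, Hess-Childs [HC] proves an upper bound for the flow of marginals, and a lower bound on a subclass of more regular paths. The initial data are deterministic, with bounded limit density and convergent energy.

The Coulomb potential, $s=d-2$, is more singular than all of these. To my knowledge, neither large deviation bound was known for it in any dimension $d\ge3$. Even the path-space law of large numbers in $\mathbb R^3$ is recent (Li and Liu [LL]).

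The main obstacle is the lower bound. Independent particles cannot serve as a trial law, because $|K|^2$ is not locally integrable. Moreover, the controlled limit equation is supercritical: in $d=3$ the usual a priori bounds on the field are those of a Leray solution of Navier–Stokes. These bounds give neither uniqueness nor convergence of the cost under mollification.

### 1.3 New results

Let $\mathbb W$ be Wiener measure with initial law $\mu_0$, and set
$$\mathcal H=\{\theta\in\mathcal P(\mathcal X):\ \theta_0=\mu_0,\ R(\theta\|\mathbb W)<\infty\}.$$
Let $\theta\in\mathcal H$. Each time marginal has a density, also written $\theta_t$. Under $\theta$ we have $dX=v^\theta dt+dW$, with a square-integrable, progressively measurable drift $v^\theta$. Put $b^\theta_t=(K*\theta_t)(X_t)$; the convolution converges absolutely almost everywhere. Define
$$I(\theta)=\frac12\,\mathbb E_\theta\int_0^T|v_t^\theta-b_t^\theta|^2dt\quad\text{for }\theta\in\mathcal H,\qquad I(\theta)=\infty\quad\text{otherwise}.$$
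The law of the frozen equation $dX=(K*\theta_t)(X)\,dt+dW$, $X_0\sim\mu_0$, is defined by Girsanov's formula:
$$\frac{d\Psi(\theta)}{d\mathbb W}=\mathbf 1_{\{\int_0^T|b^\theta|^2dt<\infty\}}\exp\Big(\int_0^Tb^\theta\cdot dX-\frac12\int_0^T|b^\theta|^2dt\Big).\tag{1.2}$$
A priori, $\Psi(\theta)$ has mass at most one.

**Theorem 1.** *Assume (A). Then $\mu^N$ satisfies the LDP in $\mathcal P(\mathcal X)$ with speed $N$ and good rate function $I$. Moreover,*
$$I(\theta)=R(\theta\|\Psi(\theta))\qquad\text{for all }\theta\in\mathcal H.$$
*If $I(\theta)<\infty$, then $\Psi(\theta)$ is a probability measure and solves the frozen equation.*

For a density $\rho$, define the *dissipation*
$$\mathcal D(\rho)=\int|K*\rho|^2\rho\,dx .$$
Thus $I(\theta)<\infty$ if and only if $\theta\in\mathcal H$ and $\int_0^T\mathcal D(\theta_t)\,dt<\infty$.

**Corollary 2.** *Assume (A).*

*(i) The flow $(\mu_t^N)_{t\le T}$ satisfies the LDP in $C([0,T];\mathcal P(\mathbb R^d))$ with the Dawson–Gärtner action*
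$$\mathcal A(\rho)=\inf\Big\{\frac12\int_0^T\!\!\int|a|^2\rho_t\,dx\,dt:\ \partial_t\rho=\tfrac12\Delta\rho-\operatorname{div}\big(\rho(K*\rho+a)\big)\Big\}.$$
*Here $\mathcal A(\rho)=\infty$ unless $\rho_0=\mu_0$, the $\rho_t$ are densities, and $\int_0^T\mathcal D(\rho_t)\,dt<\infty$.*

*(ii) $I$ has exactly one zero $\theta^*$. For each neighbourhood of $\theta^*$, the probability that $\mu^N$ lies outside it is exponentially small in $N$.*

The key is a static inequality. Let $\gamma_s$ be the centred Gaussian density with covariance $s\,\mathrm{Id}$, and let $G_sf=\gamma_s*f$.

**Theorem 3.** *Let $0\le\rho\in L^1\cap L^2(\mathbb R^d)$, let $E=K*\rho$, and suppose $\mathcal D(\rho)<\infty$. Then each of the quantities*
$$\text{(a)}\ \ s\,\|G_s\rho\|_3^3,\qquad\qquad\text{(b)}\ \ \Gamma_s(\rho):=\iint|E(x)-G_sE(x+z)|^2\gamma_s(z)\rho(x)\,dz\,dx$$
*is at most $C_d\,\mathcal D(\rho)$ for all $s>0$, and tends to $0$ as $s\to0$.*

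Part (a) places $E$ in $\dot B^{1/3}_{3,\infty}$, with decay at small scales. This is the critical class for energy conservation in fluid mechanics [CCFS]. Here it follows from finiteness of the rate. Part (b) lets us mollify any path of finite rate without increasing its cost in the limit.

### 1.4 Sources of the ideas

Lemma 2.1 combines the computation behind Weiss's monotonicity formula [We] with a cancellation obtained by integrating over the centre. It plays the role of the Melnikov–Verdera curvature identity [MV], whose direct analogue fails in higher dimensions [Fa]. Lemma 2.2 is a Gaussian relative of an estimate of Dąbrowski and Tolsa [DT], which assumes a growth condition that we do not have.

Lemma 2.3 is modelled on Costa's concavity of entropy power [Co]. Lemma 2.4 is inspired by the variational argument of Eiderman, Nazarov and Volberg [ENV]. The step from (a) to (b) uses the Constantin–E–Titi commutator [CET]. Lemma 3.3 is a path-space version of the modulated free energy argument [BJW]. Tilting followed by approximation is the classical scheme of [KOV].

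## 2. Proof of Theorem 3

Call a function $\nu\ge0$ *admissible* if it is bounded and has compact support. For such $\nu$, put $u=-g*\nu$, so that $\nabla u=K*\nu$ and $\Delta u=\nu$. Then $u$ is bounded and lies in $W^{2,p}_{\rm loc}$ for all $p<\infty$. Its gradient is Hölder continuous and is $O(|y|^{1-d})$ at infinity. Define
$$h_x(y)=u(x)-u(y)-\nabla u(y)\cdot(x-y),\qquad V_\nu(x)=\int K(y-x)\cdot\nabla u(y)\,\nu(y)\,dy .$$
By Fubini's theorem, for admissible $\nu'$,
$$\int V_\nu\,\nu'=\int(K*\nu')\cdot(K*\nu)\,\nu.\tag{2.1}$$

### 2.1 A sum-of-squares identity

**Lemma 2.1.** *For admissible $\nu$ and every $x$,*
$$\omega V_\nu(x)=d\int\frac{h_x(y)^2}{|x-y|^{d+2}}\,dy+\int\frac{u(y)-u(x)}{|x-y|^d}\,\nu(y)\,dy.\tag{2.2}$$
*Consequently,*
$$\mathcal D(\nu)=\frac d\omega\iint\frac{h_x(y)^2}{|x-y|^{d+2}}\,dy\,\nu(x)\,dx.\tag{2.3}$$

*Proof.* Fix $x$. Write $z=y-x$, $r=|z|$, $w=u-u(x)$ and $h=h_x=z\cdot\nabla w-w$. We have $\nabla h=D^2w\,z$, and $\operatorname{div}(r^{-d}z)=0$ for $r>0$. Hence, for $r>0$,
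$$\begin{aligned}
\operatorname{div}\big(r^{-d}h\nabla w\big)&=r^{-d}h\nu+r^{-d}\,\nabla w\cdot D^2w\,z-d\,r^{-d-2}h(h+w),\\
\operatorname{div}\big(-\tfrac12|\nabla w|^2r^{-d}z\big)&=-r^{-d}\,\nabla w\cdot D^2w\,z,\\
\operatorname{div}\big(\tfrac d2\,r^{-2}w^2\,r^{-d}z\big)&=d\,r^{-d-2}hw .
\end{aligned}$$
The sum of the three vector fields has divergence $r^{-d}h\nu-d\,r^{-d-2}h^2$. Both terms are integrable, because $h$ is bounded and $|h|\le Cr^{3/2}$. The flux of the sum through the sphere of radius $r$ is
$$\int_{S^{d-1}}\Big(\frac hr\,\partial_rw-\frac12|\nabla w|^2+\frac d2\frac{w^2}{r^2}\Big)(x+re)\,de .$$
This tends to $0$ as $r\to\infty$. As $r\to0$ it tends to
$$\tfrac12\int_{S^{d-1}}\big(d\,(\nabla u(x)\cdot e)^2-|\nabla u(x)|^2\big)\,de=0.$$
Therefore $\int r^{-d}h\nu=d\int r^{-d-2}h^2$. Since $\omega V_\nu(x)=\int r^{-d}(h+w)\nu$, we obtain (2.2).

Now integrate (2.2) against $\nu(x)$. The last term is absolutely integrable because $u$ is Lipschitz, and it vanishes by antisymmetry. With (2.1), this gives (2.3). ∎

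### 2.2 Flatness

For $0\le\rho\in L^1$, define
$$\beta_\rho(s,y)=\frac1s\min_{|e|=1,\ c\in\mathbb R}\int(e\cdot x-c)^2\gamma_s(y-x)\rho(x)\,dx,\qquad J_\rho(s)=\int(G_s\rho)^2\beta_\rho(s,y)\,dy .$$
Both are increasing in $\rho$.

Suppose $\rho\neq0$ and put $p=G_s\rho$. Let $s\Sigma$ be the covariance matrix of the probability density $x\mapsto\gamma_s(y-x)\rho(x)/p(y)$. Let $\lambda\ge0$ be the least eigenvalue of $\Sigma$. The definition of $\beta_\rho$ and direct differentiation give
$$\beta_\rho=p\lambda,\qquad sD^2\log p=\Sigma-\mathrm{Id}.\tag{2.4}$$
Matrix norms below are Hilbert–Schmidt norms.

**Lemma 2.2.** *For admissible $\nu$, $\ \int_0^\infty J_\nu(s)\,ds\le C_d\,\mathcal D(\nu)$.*

*Proof.* Fix $s,y$ and let $M=D^2G_su(y)$. Its trace is $p=G_s\nu(y)$, so $|M|^2\ge p^2/d$. By the definition of $h_x$, we have $\nabla G_sh_x(y)=c-Mx$, where the vector $c$ does not depend on $x$. Applying the definition of $\beta_\nu$ to each row of $M$ gives
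$$\int|\nabla G_sh_x(y)|^2\gamma_s(y-x)\nu(x)\,dx\ \ge\ s|M|^2\beta_\nu\ \ge\ \frac sd\,p^2\beta_\nu .$$
By Cauchy–Schwarz, $|\nabla G_sh|^2\le\frac ds\,G_s(h^2)$. Integrating in $y$, we get
$$J_\nu(s)\le\frac{d^2}{s^2}\iint\gamma_{2s}(x-y)\,h_x(y)^2\,dy\,\nu(x)\,dx .$$
Since $\int_0^\infty s^{-2}\gamma_{2s}(z)\,ds=c_d|z|^{-d-2}$, the claim follows from (2.3). ∎

**Lemma 2.3.** *For admissible $\nu$ and $s>0$, $\ s\|G_s\nu\|_3^3\le4\int_0^sJ_\nu(r)\,dr$.*

*Proof.* Assume $\nu\neq0$. Put
$$p=G_s\nu,\quad \ell=\log p,\quad A=\Delta\ell,\quad q=|\nabla\ell|^2,\quad Z=\nabla\ell\cdot D^2\ell\,\nabla\ell .$$
Write $\langle f\rangle=\int fp^3$ and $m(s)=\langle1\rangle$. The function $p$ has Gaussian decay, and the spatial derivatives of $\ell$ grow at most linearly. So we may integrate by parts freely.

From $\partial_sp=\frac12\Delta p$ and $\Delta p=p(A+q)$, we get $m'=-3\langle q\rangle=\langle A\rangle$ and
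$$m''=3\int p(\Delta p)^2+\tfrac32\int|\nabla p|^2\Delta p=\big\langle3A^2+\tfrac{15}2Aq+\tfrac92q^2\big\rangle .$$
Integrating the divergences of $p^3q\nabla\ell$ and $p^3(D^2\ell\,\nabla\ell-A\nabla\ell)$ gives
$$\langle3q^2+2Z+Aq\rangle=0,\qquad\langle|D^2\ell|^2\rangle=\langle A^2+3Aq-3Z\rangle .$$
Combining these identities,
$$m''=\langle A^2+2|D^2\ell|^2+3Z\rangle .$$
We have $s^2A^2\ge-2sA-1$. By (2.4), we also have
$$s^2|D^2\ell|^2\ge(1-\lambda)^2\ge1-2\lambda,\qquad s^2Z\ge-sq,\qquad\langle\lambda\rangle=J_\nu .$$
Hence $s^2m''\ge(-2sm'-m)+(2m-4J_\nu)+sm'$. Equivalently,
$$(sm-s^2m')'\le4J_\nu .$$
Now $m\le\|\nu\|_3^3$, and $-dm\le sm'\le0$ by (2.4). So $sm-s^2m'\to0$ as $s\to0$. Integrating gives $sm\le sm-s^2m'\le4\int_0^sJ_\nu$. ∎

### 2.3 Approximation by admissible densities

Simple truncation of $\rho$ could destroy cancellations in $K*\rho$. We choose the approximation by a fixed point argument instead.

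**Lemma 2.4.** *For $\rho$ as in Theorem 3, there are admissible $\nu_n\le\rho$ with $\nu_n\to\rho$ in $L^1$ and $\limsup_n\mathcal D(\nu_n)\le\mathcal D(\rho)$.*

*Proof.* Choose an admissible $\rho_n\le\rho$ with $\|\rho-\rho_n\|_1+\|\rho-\rho_n\|_2\le n^{-2}$. The set $\mathcal K=\{\nu:0\le\nu\le\rho_n\}$ is convex, compact and metrizable in the weak topology of $L^2$. Put
$$\Phi_\nu=V_\nu+n^{-1}g*\nu .$$
Convolution with $g$ or $K$ maps uniformly bounded, weakly convergent sequences with a common compact support to locally uniformly convergent sequences. Hence $\nu\mapsto\Phi_\nu$ is continuous from $\mathcal K$ to $C_{\rm loc}(\mathbb R^d)$.

The set-valued map
$$\nu\mapsto\operatorname*{argmin}_{\nu'\in\mathcal K}\int(\Phi_\nu-n)\,\nu'$$
therefore has closed graph and nonempty convex values. By the Kakutani–Fan–Glicksberg theorem it has a fixed point $\nu=\nu_n$. For this $\nu$,
$$\Phi_\nu\le n\ \text{ on }\operatorname{supp}\nu,\qquad\Phi_\nu\ge n\ \text{ a.e. on }\{\nu<\rho_n\}.\tag{2.5}$$

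We claim that
$$\int\varphi^2\nu\le n^2\int|\nabla\varphi|^2\qquad\text{for all }\varphi\in H^1(\mathbb R^d).\tag{2.6}$$
We may assume $\nu\ne0$. The potential $U=g*\nu$ is harmonic off $\operatorname{supp}\nu$ and vanishes at infinity. So it attains its maximum at some $x\in\operatorname{supp}\nu$. At this point both terms on the right of (2.2) are nonnegative, so $V_\nu(x)\ge0$. By (2.5), $U\le n^2$ everywhere. For $\varphi\in C_c^\infty$,
$$\int\varphi^2\frac\nu U=\int\nabla U\cdot\nabla\frac{\varphi^2}U=\int|\nabla\varphi|^2-\int\Big|\nabla\varphi-\varphi\frac{\nabla U}U\Big|^2 .$$
This proves (2.6).

For $f\in L^1\cap L^2$, Plancherel's theorem gives $K*f\in H^1$ and $\|\nabla(K*f)\|_2=\|f\|_2$. Apply (2.6) to the components of $K*(\rho-\rho_n)$. Since $\nu\le\rho$, we get
$$\|K*\rho_n\|_{L^2(\nu)}\le\mathcal D(\rho)^{1/2}+n^{-1}.$$
By (2.5) and (2.1),
$$\begin{aligned}
\mathcal D(\nu)+n\|\rho_n-\nu\|_1&\le\int V_\nu\,\nu+\int\Phi_\nu\,(\rho_n-\nu)\le\int V_\nu\,\rho_n+\frac1n\int(g*\rho)\rho\\
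&\le\mathcal D(\nu)^{1/2}\big(\mathcal D(\rho)^{1/2}+n^{-1}\big)+n^{-1}\|E\|_2^2 .
\end{aligned}$$
Both assertions follow. ∎

### 2.4 Conclusion

*Proof of Theorem 3(a).* Take $\nu_n$ from Lemma 2.4. By (2.4), $(G_s\nu_n)^2\beta_{\nu_n}\to(G_s\rho)^2\beta_\rho$ pointwise. Fatou's lemma and Lemma 2.2 give $\int_0^\infty J_\rho\le C_d\mathcal D(\rho)$. Since $J_{\nu_n}\le J_\rho$, Lemma 2.3 gives
$$s\|G_s\rho\|_3^3=\lim_ns\|G_s\nu_n\|_3^3\le4\int_0^sJ_\rho .$$
This proves both the bound and the convergence to zero. ∎

*Proof of Theorem 3(b).* Expanding the square,
$$\Gamma_s(\rho)=\mathcal D(\rho)-\mathcal D(G_s\rho)-2\kappa_s,\qquad\kappa_s=\int\big(G_s(\rho E)-G_s\rho\,G_sE\big)\cdot G_sE.\tag{2.7}$$
The field $E\in H^1$ is curl-free, so $\rho E=\operatorname{div}(E\otimes E-\frac12|E|^2\mathrm{Id})$. The same identity holds for $G_s\rho$ and $G_sE$. Hence
$$\kappa_s=-\int\big(\Lambda-\tfrac12(\operatorname{tr}\Lambda)\mathrm{Id}\big):\nabla G_sE,\qquad\Lambda=G_s(E\otimes E)-G_sE\otimes G_sE .$$
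The matrix $\Lambda$ is positive semidefinite, so $|\Lambda|\le\operatorname{tr}\Lambda$. Differentiating $r\mapsto G_{s-r}|G_rE|^2$ shows that
$$\operatorname{tr}\Lambda=\int_0^sG_{s-r}|\nabla G_rE|^2\,dr .$$
By Hölder's inequality and the Calderón–Zygmund bound $\|\nabla G_rE\|_3\le C\|G_r\rho\|_3$,
$$|\kappa_s|\le C\|G_s\rho\|_3\int_0^s\|G_r\rho\|_3^2\,dr\le C\sup_{r\le s}r\|G_r\rho\|_3^3 .$$
By (a), $|\kappa_s|\le C\mathcal D(\rho)$ and $\kappa_s\to0$. Fatou's lemma gives $\liminf_{s\to0}\mathcal D(G_s\rho)\ge\mathcal D(\rho)$. Since $\Gamma_s\ge0$, both claims follow from (2.7). ∎

## 3. Path measures of finite rate

We use two standard facts from Girsanov theory ([Fö], [Le], [LS, Ch. 7], [Fi, App. B]).

**(G1)** If $\theta\in\mathcal H$, then $R(\theta\|\mathbb W)=\frac12\mathbb E_\theta\int_0^T|v^\theta|^2dt$. Moreover, $\theta$-a.s.,
$$\frac{d\theta}{d\mathbb W}=\exp\Big(\int_0^T v^\theta\cdot dX-\frac12\int_0^T|v^\theta|^2dt\Big).$$

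**(G2)** Suppose $dY=v\,dt+dW$ on some filtered probability space, with $Y_0\sim\mu_0$ and $\mathbb E\int_0^T|v|^2dt<\infty$. Then $\theta=\operatorname{Law}(Y)\in\mathcal H$ and $v_t^\theta(Y)=\mathbb E[v_t\mid Y_r,\,r\le t]$. By Jensen's inequality,
$$I(\theta)\le\frac12\,\mathbb E\int_0^T|v_t-(K*\theta_t)(Y_t)|^2dt .$$

By Newton's theorem, $G_sK(x)=K(x)\int_{|z|\le|x|}\gamma_s$. This kernel is smooth, bounded together with all its derivatives, and zero at the origin. We also have the elementary bounds
$$\|K-G_sK\|_1=C\sqrt s,\qquad\big\||K|*|f|\big\|_\infty\le C\|f\|_1^{1/d}\|f\|_\infty^{1-1/d}.\tag{3.1}$$

**Lemma 3.1.** *If $I(\theta)<\infty$, then $\theta_t\in L^2$ for a.e. $t$, and $\int_0^T\Gamma_s(\theta_t)\,dt\to0$ as $s\to0$.*

*Proof.* The second claim follows from the first by Theorem 3(b) and dominated convergence. We prove the first in two steps.

*Step 1: finite Fisher information.* This is Föllmer's time reversal argument [Fö]. Let $\tau>0$ and $\varphi\in C_c^\infty((\tau,T)\times\mathbb R^d;\mathbb R^d)$. Under $\mathbb W$, the reversed process $\hat X_r=X_{T-r}$ is a Brownian bridge to $X_0$:
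$$d\hat X_r=-\frac{\hat X_r-X_0}{T-r}\,dr+d\hat W_r .$$
Put $M=\int\varphi(t,X_t)\cdot dX_t$ and $\hat M=\int\varphi(T-r,\hat X_r)\cdot d\hat W_r$. Comparing forward and backward Riemann sums gives
$$M+\hat M=\int_0^T\Big(\varphi\cdot\frac{X_t-X_0}t-\operatorname{div}\varphi\Big)dt .$$
By Cauchy–Schwarz applied to the two exponential martingales,
$$\mathbb E_{\mathbb W}\exp\Big(\tfrac12\Big(M+\hat M-\int_0^T|\varphi|^2dt\Big)\Big)\le1 .$$
Now use the entropy inequality $\mathbb E_Pf\le R(P\|Q)+\log\mathbb E_Qe^f$, together with $\mathbb E_\theta\sup_t|X_t-X_0|^2<\infty$. We obtain
$$-\iint\operatorname{div}\varphi\ \theta_t\,dx\,dt\le C_{\tau,\theta}+2\iint|\varphi|^2\theta_t\,dx\,dt .$$
Scaling $\varphi$ shows that the left side is a bounded linear functional on $L^2(\theta_t\,dx\,dt)$. By the Riesz representation theorem, for a.e. $t$ we have $\nabla\theta_t=w_t\theta_t$ with $w_t\in L^2(\theta_t)$.

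*Step 2: square integrability.* For $d=3$ this step appears in [LL]. Fix such a $t$ with $\mathcal D(\theta_t)<\infty$. Write $\rho=\theta_t$, $U=g*\rho$ and $U_s=G_sU$. For $k\ge1$, the function $\psi=\rho\wedge k$ lies in $H^1$.

Testing $-\Delta U_s=G_s\rho$ with $1-e^{-U_s/k}$ gives $\int e^{-U_s/k}|\nabla U_s|^2\le k$. Testing it with $\psi e^{-U_s/k}$ gives
$$\int\psi\,e^{-U_s/k}\,G_s\rho\le\int e^{-U_s/k}\,\nabla U_s\cdot\nabla\psi .$$
As $s\to0$, the fields $e^{-U_s/k}\nabla U_s$ are bounded in $L^2$ and converge a.e., hence weakly. Therefore
$$\int(\rho\wedge k)\,e^{-U/k}\rho\le\int|K*\rho|\,|w_t|\,\rho<\infty .$$
Let $k\to\infty$. ∎

**Lemma 3.2.** *If $\theta\in\mathcal H$ and $|v^\theta|\le A$, then $\sup_t\|\theta_t\|_\infty\le C(A,T,d)\|\mu_0\|_\infty$. In particular, $K*\theta_t$ is continuous in $x$ and bounded uniformly in $(t,x)$.*

*Proof.* We have $\partial_t\theta_t=\frac12\Delta\theta_t-\operatorname{div}j_t$ with $|j_t|\le A\theta_t$. By Duhamel's formula, the bounded function $f(t)=\|G_s\theta_t\|_\infty$ satisfies
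$$f(t)\le\|\mu_0\|_\infty+A\sqrt d\int_0^t(t-r)^{-1/2}f(r)\,dr .$$
Apply the singular Gronwall lemma and let $s\to0$. The last claim follows from (3.1) and continuity of translations in $L^1$. ∎

**Lemma 3.3 (weak–strong uniqueness).** *Let $\bar\theta\in\mathcal H$ have drift $\bar v$ with $|\bar v|\le A$, and put $a=\bar v-b^{\bar\theta}$. If $I(\theta)<\infty$ and $v^\theta=b^\theta+a$, then $\theta=\bar\theta$.*

*Proof.* Let $\sigma_t=\theta_t-\bar\theta_t$ and $e_t=K*\sigma_t$. Then $v^\theta_t=\bar v_t+e_t(X_t)$. By (G1), the relative entropy of $\theta$ with respect to $\bar\theta$ on $\mathcal F_t$ is
$$\eta(t)=\frac12\int_0^t\!\!\int|e_r|^2\theta_r\,dx\,dr<\infty .$$

Apply Itô's formula to $G_sg(Y_t-Y_t')$, where $Y,Y'$ are independent and each has law $\theta$ or $\bar\theta$. Combine the four resulting identities. We have $\int(G_sg*\sigma_t)\sigma_t=\|G_{s/2}e_t\|_2^2$. The Itô correction is nonpositive, because $-\Delta G_sg=\gamma_s$ is positive definite. Since $\sigma_0=0$,
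$$\frac12\|G_{s/2}e_t\|_2^2\le\int_0^t\Big(\mathbb E_{\bar\theta}\big[G_se_r(X_r)\cdot\bar v_r\big]-\mathbb E_\theta\big[G_se_r(X_r)\cdot v_r^\theta\big]\Big)dr .$$

Let $s\to0$. Jensen's inequality gives $\int|E-G_{2s}E|^2\rho\le\Gamma_s(\rho)$. So by Lemmas 3.1 and 3.2, $G_se\to e$ in $L^2(\theta_r\,dx\,dr)$. By (3.1) and Lemma 3.2, $G_se\to e$ in $L^1(\bar\theta_r\,dx\,dr)$. Hence
$$\frac12\|e_t\|_2^2+2\eta(t)\le\int_0^t\big|(\mathbb E_\theta-\mathbb E_{\bar\theta})[e_r(X_r)\cdot\bar v_r]\big|\,dr .\tag{3.2}$$
In particular, $\sup_t\|e_t\|_2<\infty$.

For probability measures $P,Q$ we have $\int(\sqrt{dP}-\sqrt{dQ})^2\le R(P\|Q)$. By Cauchy–Schwarz,
$$|\mathbb E_Pf-\mathbb E_Qf|^2\le2R(P\|Q)\,(\mathbb E_Pf^2+\mathbb E_Qf^2).$$
So the integrand in (3.2) is at most $A^2\eta(r)+\frac12\int|e_r|^2(\theta_r+\bar\theta_r)$. The $\theta_r$ term integrates to $\eta(t)$, and $\bar\theta_r$ is bounded. Therefore
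$$\frac12\|e_t\|_2^2+\eta(t)\le C\int_0^t\Big(\frac12\|e_r\|_2^2+\eta(r)\Big)dr .$$
Gronwall's lemma gives $\eta(T)=0$. ∎

Call a process *elementary* if it is a finite sum $\phi_t=\sum_k\phi_k\mathbf 1_{(t_k,t_{k+1}]}(t)$, where each $\phi_k:\mathcal X\to\mathbb R^d$ is bounded, continuous and $\mathcal F_{t_k}$-measurable. Elementary processes are dense among the progressively measurable elements of $L^2(\theta\otimes dt)$. One countable family, built from rational times and cylinder functions, is dense for every $\theta$. Call $\theta\in\mathcal H$ elementary if its drift is.

**Lemma 3.4 (approximation).** *If $I(\theta)<\infty$, there are elementary $\theta^n\to\theta$ with $\limsup_nI(\theta^n)\le I(\theta)$.*

*Proof. Step 1: reduction to bounded drift.* Let $X=X_0+\int v\,dt+W$ have law $\theta$, where $v=v^\theta$. Let $B$ be an independent Brownian motion. Put
$$v^A=v\mathbf 1_{\{|v|\le A\}},\qquad X^A=X_0+\int_0^\cdot v^Adt+W,\qquad\rho_t^A=\operatorname{Law}(X_t^A).$$
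For $0<s<T$, define the delayed process
$$Y^{s,A}_t=B_{t\wedge s}+X^A_{(t-s)^+}.$$
It starts from $\mu_0$ and has the bounded drift $v^A_{t-s}\mathbf 1_{\{t>s\}}$. Its marginal is $G_t\mu_0$ for $t\le s$, and $G_s\rho^A_{t-s}$ for $t\ge s$. By (G2) and (3.1),
$$I(\operatorname{Law}Y^{s,A})\le Cs+\frac12\,\mathbb E\int_0^T\big|v_t^A-(G_sK*\rho_t^A)(X_t^A+B_s)\big|^2dt .$$
Let $A\to\infty$. Since $G_sK$ is bounded and Lipschitz, the right side tends to
$$Cs+\frac12\,\mathbb E\int_0^T\big|v_t-(G_sK*\theta_t)(X_t+B_s)\big|^2dt .$$
This tends to $I(\theta)$ as $s\to0$, because Lemma 3.1 gives
$$\mathbb E\int_0^T\big|b^\theta_t-(G_sK*\theta_t)(X_t+B_s)\big|^2dt=\int_0^T\Gamma_s(\theta_t)\,dt\to0 .$$
In the same limits, $Y^{s,A}\to X$ uniformly, almost surely. By a diagonal argument we may therefore assume $|v^\theta|\le A$.

*Step 2.* Choose elementary $v^n$ with $|v^n|\le A$ and $v^n\to v^\theta$ in $L^2(\theta\otimes dt)$. Let $\theta^n\in\mathcal H$ have drift $v^n$. Then
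$$R(\theta\|\theta^n)=\frac12\,\mathbb E_\theta\int_0^T|v^\theta-v^n|^2dt\to0,$$
so $\theta^n\to\theta$ in total variation. By Lemma 3.2 and (3.1), $K*\theta^n_t\to K*\theta_t$ uniformly in $(t,x)$. The integrands defining $I(\theta^n)$ are uniformly bounded, so $I(\theta^n)\to I(\theta)$. ∎

## 4. Proof of the large deviation principle

### 4.1 Comparison with independent particles

We have $F_i=-\nabla_iH_N$, and $H_N$ is harmonic away from collisions. Hence, along (1.1), the process $H_N(\mathbf X_t)+\sum_i\int_0^t|F_i|^2dr$ is a nonnegative local martingale up to the lifetime of the solution. It is therefore a.s. bounded. So there is neither collision nor explosion, and (1.1) has a unique global solution. Let $Q_N$ be its law on $\mathcal X^N$.

Let $\mathbb W^N$ be the law of independent Brownian motions started at $\mathbf x^N$. These do not collide either. Girsanov's theorem and Itô's formula give
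$$\log\frac{dQ_N}{d\mathbb W^N}=H_N(\mathbf X_0)-H_N(\mathbf X_T)-\frac12\sum_i\int_0^T|F_i|^2dt\le C_0N-\frac12\sum_i\int_0^T|F_i|^2dt.\tag{4.1}$$

We use Sanov's theorem for deterministic initial points [DG, Theorem 3.5]. It states that, under $\mathbb W^N$, $\mu^N$ satisfies the LDP with a good rate function $I_0$, equal to $R(\cdot\|\mathbb W)$ on $\mathcal H$ and to $\infty$ elsewhere. In particular, $\mu^N$ is exponentially tight under $\mathbb W^N$. By (4.1), it is also exponentially tight under $Q_N$.

### 4.2 Limits of laws with entropy of order $N$

For elementary $\phi$, and $\theta$ with $I(\theta)<\infty$, put
$$Z_N(\phi)=\frac1N\sum_i\int_0^T\phi_t(X^i)\cdot(dX_t^i-F_i\,dt),\qquad Z(\theta,\phi)=\mathbb E_\theta\int_0^T\phi_t\cdot(v_t^\theta-b_t^\theta)\,dt .$$

**Proposition 4.1.** *Suppose $R(P_N\|Q_N)\le C_1N$ along a sequence of $N$. Then the laws of $\mu^N$ under $P_N$ are tight. Suppose $\mu^N$ converges in law along a subsequence to a random $\theta$. Then $I(\theta)<\infty$ a.s., and for each elementary $\phi$,*
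$$(\mu^N,Z_N(\phi))\to(\theta,Z(\theta,\phi))\quad\text{in law}.$$

*Proof. Step 1: tightness.* By (4.1), with $C_2=C_0+C_1$,
$$R(P_N\|\mathbb W^N)+\frac12\,\mathbb E_{P_N}\sum_i\int_0^T|F_i|^2dt\le C_2N.\tag{4.2}$$
The entropy inequality gives, for every event $B$,
$$P_N(B)\log\frac1{\mathbb W^N(B)}\le C_2N+\log2 .$$
Tightness follows from exponential tightness under $\mathbb W^N$. The same inequality gives, for $M,\delta>0$,
$$\limsup_NP_N\big(\operatorname{dist}(\mu^N,\{I_0\le M\})\ge\delta\big)\le C_2/M .$$
Thus $I_0(\theta)>M$ with probability at most $C_2/M$. So $\theta\in\mathcal H$ a.s.

*Step 2: short-range forces are negligible in measure.* Let $F_i^s=(G_sK*\mu_t^N)(X_t^i)$ and $k_s=|K-G_sK|$. Then $|F_i-F_i^s|\le\xi_i^-+\xi_i^+$, where
$$\xi_i^-=\frac1N\sum_{j<i}k_s(X_t^i-X_t^j),\qquad\xi_i^+=\frac1N\sum_{j>i}k_s(X_t^i-X_t^j).$$
Fix $t>0$ and $\alpha>0$. Under $\mathbb W^N$, the $X_t^i$ are independent with densities at most $t^{-d/2}$. Hence
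$$\mathbb E_{\mathbb W^N}\big[e^{\alpha(1\wedge\xi_i^-)}\,\big|\,X_t^1,\dots,X_t^{i-1}\big]\le1+e^\alpha t^{-d/2}\|k_s\|_1 .$$
Iterating over $i$ and applying the entropy inequality,
$$\mathbb E_{P_N}\frac1N\sum_i1\wedge\xi_i^-\le\alpha^{-1}\big(C_2+e^\alpha t^{-d/2}\|k_s\|_1\big).$$
The same bound holds for $\xi_i^+$, by reversing the order of the particles. Let $s\to0$ and then $\alpha\to\infty$. By dominated convergence in $t$,
$$\lim_{s\to0}\ \sup_N\ \mathbb E_{P_N}\frac1N\sum_i\int_0^T1\wedge|F_i-F_i^s|\,dt=0.\tag{4.3}$$

*Step 3: finite dissipation.* For $L\ge1$, let $\chi_L$ be the projection onto the closed ball of radius $L$. Then
$$|\chi_L(x)-\chi_L(y)|\le2L(1\wedge|x-y|),\qquad|x-\chi_L(x)|\le|x|^2/L.\tag{4.4}$$
For any $\vartheta\in\mathcal P(\mathcal X)$, put $b_t^{\vartheta,L,s}=\chi_L\big((G_sK*\vartheta_t)(X_t)\big)$. If $\vartheta\in\mathcal H$, its marginals have densities. In that case $b^{\vartheta,L,s}\to\chi_L(b^\vartheta)$ holds $\vartheta\otimes dt$-a.e. as $s\to0$.

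The map $\vartheta\mapsto\mathbb E_\vartheta\int_0^T|b^{\vartheta,L,s}|^2dt$ is bounded and continuous. By (4.2)–(4.4), its mean at $\mu^N$ is at most $2C_2+o(1)$ as $s\to0$, uniformly in $N$. Let $N\to\infty$, then $s\to0$, then $L\to\infty$. We find that $\int_0^T\mathcal D(\theta_t)\,dt$ has mean at most $2C_2$. Hence $I(\theta)<\infty$ a.s.

*Step 4: convergence of $Z_N$.* The functional
$$Z^{L,s}(\vartheta)=\mathbb E_\vartheta\Big[\sum_k\phi_k\cdot\chi_L(X_{t_{k+1}}-X_{t_k})-\int_0^T\phi_t\cdot b_t^{\vartheta,L,s}dt\Big]$$
is bounded and continuous. By (4.2) and the entropy inequality, $\mathbb E_{P_N}\frac1N\sum_i|X^i_{t_{k+1}}-X^i_{t_k}|^2$ is bounded in $N$. So (4.2)–(4.4) give
$$\limsup_{s\to0}\ \sup_N\ \mathbb E_{P_N}|Z_N(\phi)-Z^{L,s}(\mu^N)|\le C_\phi/L .$$
Also $\lim_{L\to\infty}\lim_{s\to0}Z^{L,s}(\theta)=Z(\theta,\phi)$ a.s., since $I(\theta)<\infty$. The joint convergence in law follows. ∎

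### 4.3 The local upper bound

Write $B(\theta,\delta)$ for a metric ball in $\mathcal P(\mathcal X)$. We show that, for every $\theta$,
$$\lim_{\delta\to0}\limsup_N\frac1N\log Q_N\big(\mu^N\in B(\theta,\delta)\big)\le-I(\theta).\tag{4.5}$$
Suppose the left side exceeds $-c$, where $c<\infty$. Along a subsequence there are $\delta_N\to0$ such that the events $B_N=\{\mu^N\in B(\theta,\delta_N)\}$ satisfy $Q_N(B_N)\ge e^{-cN}$.

Let $P_N=Q_N(\cdot\mid B_N)$. Then $R(P_N\|Q_N)\le cN$, and $\mu^N\to\theta$ under $P_N$. By Proposition 4.1, $I(\theta)<\infty$. The proposition also shows that, for elementary $\phi$,
$$S_N:=Z_N(\phi)-\frac12\mathbb E_{\mu^N}\int_0^T|\phi|^2dt\ \longrightarrow\ S:=Z(\theta,\phi)-\frac12\mathbb E_\theta\int_0^T|\phi|^2dt$$
in $P_N$-probability. Under $Q_N$, $e^{NS_N}$ is the terminal value of an exponential martingale. So for $\varepsilon>0$ and large $N$,
$$1=\mathbb E_{Q_N}e^{NS_N}\ge\tfrac12e^{-cN}e^{N(S-\varepsilon)} .$$
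Thus $S\le c$. The supremum of $S$ over elementary $\phi$ is $I(\theta)$. This proves (4.5).

### 4.4 The lower bound

We show that, for every open set $O$ and every $\bar\theta\in O$,
$$\liminf_N\frac1N\log Q_N(\mu^N\in O)\ge-I(\bar\theta).\tag{4.6}$$
By Lemma 3.4 we may assume that $\bar\theta$ is elementary. Put $a=v^{\bar\theta}-b^{\bar\theta}$. By Lemma 3.2, $a$ is bounded, and each $a_t$ is continuous on $\mathcal X$. Define
$$\frac{dP_N}{dQ_N}=\exp\Big(\sum_i\int_0^Ta_t(X^i)\cdot dW_t^i-\frac12\sum_i\int_0^T|a_t(X^i)|^2dt\Big).$$
Then $R(P_N\|Q_N)\le CN$. Under $P_N$, the processes $\tilde W^i=W^i-\int_0^\cdot a_t(X^i)\,dt$ are independent Brownian motions. Hence, for elementary $\phi$,
$$Z_N(\phi)-\mathbb E_{\mu^N}\int_0^T\phi\cdot a\,dt=\frac1N\sum_i\int_0^T\phi_t(X^i)\cdot d\tilde W^i_t\to0\quad\text{in }L^2(P_N).$$

Let $\theta$ be any limit in law of $\mu^N$ under $P_N$. By Proposition 4.1, almost surely $I(\theta)<\infty$ and
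$$Z(\theta,\phi)=\mathbb E_\theta\int_0^T\phi\cdot a\,dt$$
for all $\phi$ in the countable dense family. So $v^\theta=b^\theta+a$, and Lemma 3.3 gives $\theta=\bar\theta$.

Thus $\mu^N\to\bar\theta$ in $P_N$-probability. It follows that
$$\frac1N\log\frac{dP_N}{dQ_N}=\frac1N\sum_i\int_0^Ta_t(X^i)\cdot d\tilde W^i_t+\frac12\mathbb E_{\mu^N}\int_0^T|a|^2dt\ \to\ I(\bar\theta)$$
in $P_N$-probability. Hence $Q_N(\mu^N\in O)\ge\frac12e^{-N(I(\bar\theta)+\varepsilon)}$ for every $\varepsilon>0$ and large $N$. This proves (4.6).

The bounds (4.5) and (4.6) give the weak LDP and the lower semicontinuity of $I$ [DZ, Theorem 4.1.11]. Exponential tightness upgrades this to the full LDP with good rate function [DZ, Lemma 1.2.18].

## 5. The relative entropy form and Corollary 2

**The identity $I(\theta)=R(\theta\|\Psi(\theta))$.** Let $\theta\in\mathcal H$. If $\int_0^T|b^\theta|^2dt=\infty$ with positive $\theta$-probability, both sides are infinite. Otherwise $\theta\ll\Psi(\theta)$. By (G1) and (1.2), $\theta$-a.s.,
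$$\log\frac{d\theta}{d\Psi(\theta)}=M_T+\frac12\langle M\rangle_T,\qquad M=\int_0^\cdot(v^\theta-b^\theta)\cdot dW .$$
If $\mathbb E_\theta\langle M\rangle_T<\infty$, the expectation equals $I(\theta)$.

In the remaining case, note that $\mathbb E_\theta\exp(-\frac12M_T-\frac18\langle M\rangle_T)\le1$. So $M_T+\frac14\langle M\rangle_T$ has an integrable negative part. The expectation of $M_T+\frac12\langle M\rangle_T$ is then $+\infty=I(\theta)$.

The remaining proofs use the following observation.

**(E)** Let $\theta\in\mathcal P(\mathcal X)$ and $s>0$. The solution of $dY=(G_sK*\theta_t)(Y)\,dt+dW$ with $Y_0\sim\mu_0$ has marginal densities at most $\|\mu_0\|_\infty$.

Indeed, the drift has divergence $G_s\theta_t\ge0$. So for each Brownian path, the flow is a diffeomorphism with Jacobian at least one.

**$\Psi(\theta)$ has mass one when $I(\theta)<\infty$.** Write $E_t=K*\theta_t$. By Plancherel's theorem, $\|E_t\|_2^2=\int_0^\infty\|G_s\theta_t\|_2^2\,ds$. Also
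$$\|G_s\theta_t\|_2^2\le\min\big(\|G_s\theta_t\|_3^{3/2},\,s^{-d/2}\big).$$
By Lemma 3.1 and Theorem 3(a), $\|E_t\|_2^2\le C(1+\mathcal D(\theta_t)^{1/2})$ for a.e. $t$. So $E\in L^2([0,T]\times\mathbb R^d)$.

Let $\psi^s$ be the law of $Y$ in (E). Then
$$R(\psi^s\|\psi^{s'})\le\frac12\|\mu_0\|_\infty\int_0^T\|G_sE_t-G_{s'}E_t\|_2^2\,dt\to0\qquad(s,s'\to0).$$
By Pinsker's inequality, the densities $d\psi^s/d\mathbb W$ are Cauchy in $L^1(\mathbb W)$. The marginals of $\mathbb W$ are bounded too, so these densities converge in probability to (1.2). Hence $\Psi(\theta)$ has mass one. It solves the frozen equation by Girsanov's theorem. This completes the proof of Theorem 1. ∎

*Proof of Corollary 2.* (i) By the contraction principle, the flow satisfies the LDP with rate $\inf\{I(\theta):\theta_t=\rho_t\text{ for all }t\}$.

Given such a $\theta$ with $I(\theta)<\infty$, put $a(t,x)=\mathbb E_\theta[v^\theta_t-b_t^\theta\mid X_t=x]$. Itô's formula and Jensen's inequality give $\mathcal A(\rho)\le I(\theta)$.

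Conversely, let $a$ have finite cost in the definition of $\mathcal A(\rho)$. Then $K*\rho+a\in L^2(\rho_t\,dx\,dt)$. The superposition principle [Tr, Theorem 2.5] states that a weakly continuous probability solution of a Fokker–Planck equation, with coefficients integrable against it, is the marginal flow of a solution of the associated martingale problem. This gives a law $\theta$ with marginals $\rho_t$ and drift $K*\rho+a$. By (G2), $I(\theta)\le\frac12\iint|a|^2\rho$.

(ii) Let $\theta^s$ solve the McKean–Vlasov equation with the bounded Lipschitz kernel $G_sK$ and initial law $\mu_0$. By (E) and (3.1),
$$\|\theta_t^s\|_\infty\le\|\mu_0\|_\infty,\qquad I(\theta^s)\le\tfrac T2\|\mu_0\|_\infty^2\|K-G_sK\|_1^2\to0 .$$
Since $I$ is good, there is a limit point $\theta^*$ with $I(\theta^*)=0$. Its marginals are at most $\|\mu_0\|_\infty$, so its drift $b^{\theta^*}$ is bounded. Lemma 3.3 with $a=0$ shows that $\theta^*$ is the only zero of $I$.

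A good rate function has a positive infimum on any closed set that contains no zero. The upper bound therefore gives the exponential decay. ∎

**Scope.** The proof uses the harmonicity of $g$, so it does not cover the sub-Coulomb potentials of [HC]. For i.i.d. initial data, Theorem 1 is a statement conditional on the initial positions.
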